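\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bE}{\mathbf E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bx}{\mathbf x}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
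\newcommand{\cO}{\mathcal O}
\newcommand{\sS}{\mathscr S}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fw}{\mathfrak w}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Deff}{D_{\mathrm{eff}}}
\newcommand{\Dom}{\operatorname{Dom}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\av}[1]{\operatorname{Av}\Big[#1\Big]}
\renewcommand{\phi}{\varphi}

\title[The stochastic Burgers equation with a general flux]
{Quantitative Gaussian fluctuations for the stochastic Burgers equation
with a general flux in dimension $d\ge3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the conservative SPDE
$\partial_tu=\frac12\Delta u+\nabla\cdot F(u)+\nabla\cdot\xi$ in the
super-critical dimensions $d\ge3$, mollified at unit scale so that white noise
is invariant. Cannizzaro, Gubinelli and Toninelli proved that for quadratic $F$
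the diffusive scaling limit on the torus is a stochastic heat equation with
renormalised diffusivity, and asked for the same result for other
nonlinearities, such as polynomials. We prove it for every measurable
$F\colon\R\to\R^d$ with a finite Gaussian moment of order $50d$, on the torus
and on the whole space. No smallness or regularity of $F$ is needed. The
convergence has an algebraic rate and holds conditionally on the initial datum.
The diffusivity is enhanced in a direction $e$ if and only if $e\cdot F$ is not
affine. The proof replaces the graded sector condition by a commutator estimate
for a cut-off in the spatial diameter of Wiener chaos kernels.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

A super-critical SPDE is expected to look linear at large scales. Its
nonlinearity nevertheless acts at the microscopic scale with strength of order
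one, and it changes the coefficients of the limit. Unless the coupling is small,
this effect cannot be treated as a perturbation. We study it for the equation
\begin{equation}\label{e:formal}
\partial_tu=\tfrac12\Delta u+\nabla\cdot F(u)+\nabla\cdot\xi ,
\end{equation}
where $u$ is a scalar field in $d$ space dimensions, $\xi$ is an $\R^d$-valued
space-time white noise and $F\colon\R\to\R^d$ is the \emph{flux}. It goes back to
van Beijeren, Kutner and Spohn \cite{BKS} as a model of driven diffusive systems
with one conservation law. The choice $F(u)=\fw u^2$, $\fw\in\R^d$, gives the
Stochastic Burgers Equation (SBE), which is sub-critical for $d=1$, critical for
$d=2$ and super-critical for $d\ge3$.

Cannizzaro, Gubinelli and Toninelli \cite{CGT} showed that the regularised
stationary SBE on the torus converges to a Stochastic Heat Equation (SHE) with
enhanced diffusivity. They used diffusive scaling for $d\ge3$ and weak coupling
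scaling for $d=2$. The first open problem in \cite[Section~1.2]{CGT} is to
replace $u^2$ by a more general function, for instance a polynomial.

The critical dimension has since seen much progress. Cannizzaro, Moulard and
Toninelli \cite{CMT} obtained the superdiffusive Gaussian limit of the SBE at
fixed coupling, and Moulard \cite{Mou} that of the asymmetric simple exclusion
process. Cannizzaro, Klose and Moulard \cite{CKM} extended \cite{CMT} to a large
class of smooth unidirectional fluxes. They show that only the quadratic term in
the Hermite expansion of $F$ contributes to the limit. The same reduction
underlies the weak universality results in $d=1$ \cite{HQ,GP}.

For $d\ge3$ no such reduction is available: we will see that each nonlinear
Hermite polynomial, taken alone, enhances the diffusivity. The fixed coupling
results that we know of have a quadratic structure. Besides \cite{CGT}, they
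concern the asymmetric simple exclusion process \cite{LY,CLO} and the
Landau--Lifshitz Navier--Stokes equation \cite{KRYZ}. These proofs rest on a
\emph{graded sector condition} \cite[Section~2.7.4]{KLO}. It requires the
skew-symmetric part of the generator to change the degree $n$ of a function by a
bounded amount, with a relative norm that grows slowly in $n$. For a polynomial
flux of degree $m$, counting creation and annihilation operators suggests the
growth $n^{(m-1)/2}$, which is too fast when $m$ is large. For a non-polynomial
flux the change of degree is unbounded.

In this paper we solve the problem for $d\ge3$ by a method that uses no sector
condition, and which is moreover quantitative. Algebraic rates are known for
\emph{reversible}, uniformly elliptic particle systems through the work of
Giunti, Gu and Mourrat \cite{GGM}, Gu, Mourrat and Nitzschner \cite{GMN} and
Funaki, Gu and Wang \cite{FGW}. We borrow a localisation idea from these papers,
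as explained in Section~\ref{sec:idea}.

\subsection{The equation and main result}

Throughout, $d\ge3$. The macroscopic domain $\X$ is either $\R^d$ or the torus of
side $2\pi$, and $\X_\eps=\eps^{-1}\X$ is the microscopic one. Fix a smooth even
function $\rho$, supported in the unit ball, with $\int\rho=1$. The regularised
equation on $\X_\eps$ is
\begin{equation}\label{e:SBE}
\partial_tu=\tfrac12\Delta u+\nabla\cdot\rho*F(\rho*u)+\nabla\cdot\xi .
\end{equation}
Let $\P$ be the law of spatial white noise. Under $\P$, the variable
$v(x)=\rho*u(x)$ has the centred Gaussian law $\gamma$ of variance
$\sigma^2=\int\rho^2$. Since $F$ may be discontinuous and the volume infinite, we
use a martingale notion of solution, modelled on \cite{GJ}. We write $\sS$ for
the Schwartz space.

\begin{definition}\label{def:sol}
Let $F\in L^2(\gamma;\R^d)$. A \emph{stationary solution} of \eqref{e:SBE} is a
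continuous $\sS'(\X_\eps)$-valued process $(u_t)_{t\ge0}$ with the following
properties.
\begin{enumerate}
\item[(a)] Each $u_t$ has law $\P$.
\item[(b)] For every $\phi\in\sS$, the process
\[
u_t(\phi)-u_0(\phi)-\int_0^t\Big(\tfrac12u_s(\Delta\phi)
-\int F(\rho*u_s)\cdot\nabla\rho*\phi\Big)\dd s
\]
is a martingale in the filtration of $u$, with quadratic variation
$t\|\nabla\phi\|_{L^2}^2$.
\item[(c)] For every $T$, the process $(u_{T-t})_{t\le T}$ satisfies (b) with $-F$
in place of $F$.
\end{enumerate}
We denote its law by $\bP$ and the expectation by $\bE$.
\end{definition}

Stationary solutions always exist, see Appendix~\ref{a:exist}. Our results hold
for all of them, so uniqueness plays no role. On the torus, for locally Lipschitz
$F$, the definition gives the usual pathwise unique solution started from white
noise.

The linear part of $F$ transports the field, so we rescale in a moving frame:
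\begin{equation}\label{e:scaling}
\eta^\eps_t(x)=\eps^{-d/2}u_{t/\eps^2}\big(\eps^{-1}x-\eps^{-2}ct\big),
\qquad c=\sigma^{-2}\int yF(y)\,\gamma(\mathrm dy).
\end{equation}
Let $(\cF^\eps_t)_t$ be the filtration of $\eta^\eps$.

\begin{theorem}\label{thm:main}
Let $d\ge3$ and $F\in L^p(\gamma;\R^d)$ with $p=50d$. There exist a symmetric
matrix $\Deff\ge I$ and an exponent $\alpha>0$, depending only on $d,\rho,F$,
such that the following holds for every $T>0$ and every family of stationary
solutions of \eqref{e:SBE}.
\begin{enumerate}
\item[(i)] As $\eps\to0$, $\eta^\eps$ converges in law in $C([0,T],\sS'(\X))$ to
the solution of
\begin{equation}\label{e:SHE}
\partial_t\eta=\tfrac12\nabla\cdot\Deff\nabla\eta+\nabla\cdot\Deff^{1/2}\xi
\end{equation}
started from an independent spatial white noise.
\item[(ii)] Let $P_t=\exp(\frac t2\nabla\cdot\Deff\nabla)$. For
$\phi\in\sS(\X)$ and $0\le s\le t\le T$,
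\[
\Big\|\bE\big[e^{i\eta^\eps_t(\phi)}\,\big|\,\cF^\eps_s\big]
-e^{i\eta^\eps_s(P_{t-s}\phi)
-\frac12(\|\phi\|_{L^2}^2-\|P_{t-s}\phi\|_{L^2}^2)}\Big\|_{L^2(\bP)}
\le C\eps^\alpha .
\]
The constant $C$ is independent of $\eps,s,t$, and is uniform for $\phi$ in
bounded subsets of $\sS(\X)$.
\item[(iii)] A vector $e\in\R^d$ satisfies $e\cdot\Deff e=|e|^2$ if and only if
$e\cdot F$ agrees almost everywhere with an affine function.
\end{enumerate}
\end{theorem}

The hypothesis allows every measurable flux with
$|F(y)|\le Ce^{C|y|^a}$ for some $a<2$, and in particular every polynomial. If
$F=\fw F_0$ with $\fw\neq0$ and $F_0$ scalar and not affine, (iii) gives
$\Deff=I+D\,\fw\otimes\fw$ with $D>0$. This is the form of the limit found in
\cite{CGT} for $F_0(y)=y^2$. To our knowledge, the rate in (ii) and the case
$\X=\R^d$ are new in $d\ge3$ even for the quadratic flux.

Part (ii) also covers some non-stationary initial data. If $q_\eps$ is a
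probability density with respect to $\P$, then $q_\eps(\eta^\eps_0)\bP$ is the
law of a solution whose rescaled initial datum has law $q_\eps\P$.

\begin{corollary}\label{cor:nonstat}
In the setting of Theorem~\ref{thm:main}, assume that the densities $q_\eps$ are
uniformly integrable, or that $\|q_\eps\|_{L^2(\P)}=o(\eps^{-\alpha})$. Then,
under $q_\eps(\eta^\eps_0)\bP$, the finite-dimensional distributions of
$\eta^\eps_t-P_t\eta^\eps_0$ converge to those of the solution of \eqref{e:SHE}
started from $0$.
\end{corollary}

\begin{remark}
We regularise with a compactly supported mollifier, as in \cite{CMT,CKM}. In
\cite{CGT} a sharp Fourier cut-off is chosen for convenience (see Remark~1.1
there), and the conserved zero mode is set to zero. Our proof uses the compact
support of $\rho$ and does not cover the sharp cut-off.
\end{remark}

\subsection{Open problems}

Theorem~\ref{thm:main} leaves the following questions open.
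\begin{itemize}
\item The value $p=50d$ is not optimised. The natural hypothesis for (i) is
$F\in L^2(\gamma)$. Under it we prove existence and tightness
(Lemma~\ref{l:exist} and Proposition~\ref{p:tight}), but we cannot identify the
limit.
\item Our exponent $\alpha$ is small. When $F$ has a quadratic Hermite component,
scaling suggests the rate $\eps^{\min(d/2-1,1)}$, up to a logarithm in $d=4$.
\item Corollary~\ref{cor:nonstat} does not reach initial data that are far from
white noise at the microscopic scale, such as $u_0=0$.
\end{itemize}

\subsection{Idea of the proof}\label{sec:idea}

As in \cite{LY,CGT}, the goal is a fluctuation-dissipation relation. Let $\cL$ be
the generator and $F^\circ$ the nonlinear part of $F$. We look for a function $h$
of the field in a box of side $L$ such that
\[
F^\circ(v(0))+\cL h=\text{a gradient term}+\text{a remainder},
\]
where slowly varying averages of the remainder have $H_{-1}$ norm
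$O(L^{-\beta})$. Theorem~\ref{thm:main} follows from this by It\^o's formula, with
$L$ a small power of $1/\eps$.

To find $h$ we truncate the flux at height $K=L^{1/6}$ and solve a massive
generator equation on a torus of side comparable to $L$. We view the chaos kernels
of the solution $\chi$ as a function of finite point configurations. Rather than
bounding the \emph{number} of points, which is what a sector condition does, we
bound their \emph{diameter}. For this we multiply the kernels by a cut-off
$w_\ell$, which is a smoothed conditional expectation on a box of side $\ell$,
averaged over the position of the box. Cut-offs made of averaged conditional
expectations are used in the Caccioppoli inequalities of \cite{GGM,FGW}, and
related spatial cut-offs appear earlier in \cite{JLQY}.

The main new ingredient is Lemma~\ref{l:comm}, which bounds the commutator of
$w_\ell$ with the generator. Its leading term depends on the flux only through the
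$L^2(\gamma)$ norm. The height $K$ appears only with a factor $\ell^{-1/5}$. A
variant of the hole-filling argument \cite{Wid} then shows that the energy of
$\chi$ decays algebraically in the diameter beyond the scale $K^5\ll L$, with an
exponent independent of $K$. Hence $\chi$ can be localised. Finally, the maximum
principle bounds $\chi$ by a power of $L$, and the moment assumption lets us remove
the truncation.

\subsection*{Organisation of the article}

Section~\ref{sec:gen} contains the analysis of the generator. The
fluctuation-dissipation relation is stated in Section~\ref{sec:generator} and proved
in Sections~\ref{sec:apriori}--\ref{sec:FD}. The matrix $\Deff$ is constructed in
Section~\ref{sec:diff}. Section~\ref{sec:conv} proves Theorem~\ref{thm:main} and
Corollary~\ref{cor:nonstat}. Appendix~\ref{a:exist} constructs stationary solutions.

\subsection*{Notation and Wiener space analysis}

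Constants in $\lesssim$ depend only on $d,\rho,F$, and on $T$ and the test function
$\phi$ once these are fixed. The parameter $L$ is always larger than a constant
$L_*(d,\rho,F)$. In $L^C$ the exponent $C\ge1$ depends only on $d$ and may change
from line to line. We put $\Lambda_\ell=[-\ell/2,\ell/2]^d$.

On a torus of side $M$, or on $\R^d$ with $M=\infty$, the Hardy and Sobolev
inequalities give, for every point $y$ and measurable set $E$,
\begin{equation}\label{e:HS}
\int\frac{\phi(x)^2}{|x-y|^2}\dd x+|E|^{-2/d}\int_E\phi^2
\lesssim\int|\nabla\phi|^2+M^{-2}\int\phi^2 .
\end{equation}

We use standard facts on Wiener space from \cite{Nua}. The norm and scalar product
of $L^2(\P)$ are $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$. We identify
$f=\sum_nI_n(f_n)\in L^2(\P)$ with its \emph{kernel}, the symmetric function
$f(\bx)=f_n(x_1,\dots,x_n)$ of a configuration $\bx=(x_1,\dots,x_n)$ of any length
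$n$. With $\mathrm dm=\sum_nn!\,\mathrm dx_1\cdots\mathrm dx_n$ we have
$\|f\|^2=\int f^2\dd m$. Inside an integral against $m$, or when multiplied by a
function of $\bx$, the symbol $f$ means the kernel. Inside $\E$ or
$\|\cdot\|_\infty$ it means the random variable. We write $f^{\ge2}$ for the
projection on the chaoses of order at least $2$. Further, $\nabla_i$ is the
gradient in $x_i$, and $|\nabla f|^2=\sum_i|\nabla_if|^2$. The operators $\cN$ and
$S$ act on kernels by
\[
\cN f=nf,\qquad Sf=-\tfrac12\sum_i\Delta_if .
\]

The Malliavin derivative $D_yf$ has kernels $nf_n(y,\cdot)$. Hence, for $q\ge0$,
\begin{equation}\label{e:Dkernel}
\iint q(y;\bx)\,(D_yf)(\bx)^2\dd m\dd y
=\int\sum_iq(x_i;\bx\setminus x_i)\,f(\bx)^2\dd m .
\end{equation}
The same holds with $|\nabla_yD_yf|^2$ on the left and $|\nabla_if|^2$ on the right.
We set
\[
|Df|^2=\int(D_yf)^2\dd y,\qquad \Upsilon(f)=\int|\nabla_yD_yf|^2\dd y ,
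\]
so that $\E\Upsilon(f)=2\langle f,Sf\rangle$.

For a contraction $O$ of $L^2$, the operator $\Gamma(O)$ applies $O$ to each variable
of the kernel. By Mehler's formula,
\[
\Gamma(O)f(u)=\E'f\big(O^*u+(1-O^*O)^{1/2}u'\big),
\]
with $u'$ an independent white noise. So $\Gamma(O)$ is a Markov operator, and
$D\Gamma(O)f=O\,\Gamma(O)Df$. If $O$ is multiplication by a function $\theta$, then
$\Gamma(\theta)$ multiplies kernels by $\prod_i\theta(x_i)$. In particular
$\Gamma(\one_\Lambda)$ is the conditional expectation given the noise in $\Lambda$.

We call $f$ \emph{local in} $\Lambda$ if $f=\Gamma(\one_\Lambda)f$, and \emph{local}
if this holds for some bounded $\Lambda$. A function that is local in a cube is
defined on $\R^d$ and on every large enough torus. With $\tau_z$ the translation by
$z$, we put
\[
f[\psi]=\int\psi(z)\,\tau_zf\dd z .
\]
If $f$ is centred and local in $\Lambda_{2L}$, independence of distant translates
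gives
\begin{equation}\label{e:range}
\|f[\psi]\|\lesssim L^{d/2}\|f\|\,\|\psi\|_{L^2}.
\end{equation}
Finally, on $\X_\eps$ we use the norms $\|f\|_{\pm1}=\|(\eps^2+S)^{\pm1/2}f\|$.

\section{The equation and its generator}\label{sec:gen}

In this section we construct approximate solutions of the generator equation and use
them to define the diffusivity. No dynamics is involved.

\subsection{The generator for a general flux}\label{sec:generator}

Call $H\in L^2(\gamma;\R^d)$ \emph{reduced} if $\int H\dd\gamma=\int yH\dd\gamma=0$.
The function $F^\circ(y)=F(y)-\int F\dd\gamma-cy$ is reduced. For reduced $H$ and
$K\ge1$, let $H^K=H\one_{|H|\le K}-b_0-b_1\operatorname{sgn}$, where
$b_0,b_1\in\R^d$ are chosen to make $H^K$ reduced. Then
\begin{equation}\label{e:trunc}
|b_0|+|b_1|+\|H-H^K\|_{L^2(\gamma)}\lesssim\|H\one_{|H|>K}\|_{L^2(\gamma)} .
\end{equation}

By It\^o's formula, the process $u_t(\cdot-ct)$ has, on cylinder polynomials, the
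generator
\begin{equation}\label{e:gen}
\cL=-S+\cB+\cA_{F^\circ},\qquad
\cA_Hf=-\int H(v(x))\cdot\nabla a_f(x)\dd x,\qquad a_f=\rho*Df .
\end{equation}
Here $\cB=\sum_i\fb_i$, where $\fb_i$ is the skew-symmetric operator
$\fb\phi=c\cdot\nabla(\phi-\rho*\rho*\phi)$ applied in the variable $x_i$. The time
reversed process has generator $\cL^*=-S-\cB-\cA_{F^\circ}$.

The symbol of $\fb$ is $O(|k|^2\wedge|k|^3)$, so $\|\cB f\|\lesssim\|Sf\|$. We also
have
\[
\phi(x)-\rho*\rho*\phi(x)=\int\rho*\rho(y)\int_0^1y\cdot\nabla\phi(x-sy)\dd s\dd y .
\]
Therefore there is a finite matrix-valued measure $\Psi$, supported in
$\{|y|\le2\}$, such that
\begin{equation}\label{e:onebody}
\langle g,(S-\cB)f\rangle
=\iint\sum_i\nabla_ig(\bx)\cdot\Psi(\mathrm dy)\,\nabla_if(\bx^{i,y})\dd m ,
\end{equation}
where $\bx^{i,y}$ is obtained from $\bx$ by replacing $x_i$ with $x_i-y$.

Let $\cC$ be the space of local $f\in\Dom(\cN+S)$ with $|Df|\in L^\infty(\P)$. If
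$f\in\cC$ is local in $\Lambda_L$, then $\cL f$ is local in $\Lambda_{L+4}$, and
Cauchy--Schwarz gives
\begin{equation}\label{e:Acrude}
\|\cA_Hf\|\lesssim L^{d/2}\|H\|_{L^2(\gamma)}\big\||Df|\big\|_\infty .
\end{equation}
The next lemma is the analogue of writing a divergence-free drift in terms of a
stream matrix, a classical device for diffusions in random flows \cite{KLO}.

\begin{lemma}\label{l:stream}
Let $H$ be reduced and bounded. There is $G\colon\R\to\R^d$ with $\int G\dd\gamma=0$
and $\|G\|_{L^q(\gamma)}\lesssim\|H\|_{L^q(\gamma)}$ for $q=2,\infty$, such that
\begin{equation}\label{e:stream}
\langle g,\cA_Hf\rangle=\E\int G(v(x))\cdot\big(a_f\nabla a_g-a_g\nabla a_f\big)(x)\dd x
\end{equation}
for all local $f,g\in\Dom(\cN^{1/2})$. For every reduced $H$, bounded or not, $\cA_H$
is skew-symmetric on $\cC$.
\end{lemma}

\begin{proof}
Let $\cO=-\sigma^2\partial_y^2+y\partial_y$. Put
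$\tilde G=(1+\cO)^{-1}H=\int_0^\infty e^{-t}e^{-t\cO}H\dd t$ and $G=\tilde G'$. The
operator $\partial_ye^{-t\cO}$ has norm at most $\sigma^{-1}(e^{2t}-1)^{-1/2}$ on
$L^2(\gamma)$ and on $L^\infty$, which gives the two bounds. As $\tilde G$ is reduced,
$\int G\dd\gamma=\sigma^{-2}\int y\tilde G\dd\gamma=0$. Moreover
$H=\tilde G+(yG-\sigma^2G')$.

First let $H$ be a reduced polynomial and $f,g$ local cylinder polynomials. Put
$a^{(2)}(x)=\iint\rho(x-y)\nabla\rho(x-y')D_yD_{y'}f\dd y\dd y'$. Gaussian
integration by parts in $v(x)$ gives
\[
\E\big[g\,(vG(v)-\sigma^2G'(v))\cdot\nabla a_f\big]
=\E\big[G(v)\cdot(a_g\nabla a_f+ga^{(2)})\big].
\]
Next integrate by parts in $x$, and then in the Gaussian vector $\nabla v(x)$, which
is independent of $v(x)$:
\[
\int\E\big[g\,\tilde G(v)\cdot\nabla a_f\big]
=-\int\E\big[ga_f\,G(v)\cdot\nabla v\big]
=-\int\E\big[G(v)\cdot(a_f\nabla a_g+ga^{(2)})\big].
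\]
Adding the two identities gives \eqref{e:stream}. By density it extends to all reduced
$H$, and then, for bounded $H$, to local $f,g\in\Dom(\cN^{1/2})$. The last claim
follows by applying \eqref{e:stream} to $H^K$ and letting $K\to\infty$ with
\eqref{e:trunc} and \eqref{e:Acrude}.
\end{proof}

We can now state the fluctuation-dissipation relation. For the rest of
Section~\ref{sec:gen}, $F$ satisfies the hypothesis of Theorem~\ref{thm:main}.

\begin{theorem}\label{thm:FD}
There are $\beta,\eps_0>0$ with the following property. For every $L\ge L_*$ and
$1\le j\le d$ there is $h_j=h_j^{\ge2}\in\cC$, local in $\Lambda_L$, such that $h_j$
and $R_j=F^\circ_j(v(0))+\cL h_j$ satisfy:
\begin{enumerate}
\item[(a)] $\big\||h_j|+|Dh_j|+\Upsilon(h_j)\big\|_\infty+\|R_j\|\le L^C$;
\item[(b)] $R_j=u(k_j)+R_j^{\ge2}$, where $k_j\in L^2(\Lambda_{L+4})$ and
$\int k_j=0$;
\item[(c)] if $\eps L\le\eps_0$ and $\psi\in\sS(\X_\eps)$, then
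$\|R_j^{\ge2}[\psi]\|_{-1}\lesssim L^{-\beta}\|\psi\|_{L^2}+L^C\|\nabla\psi\|_{L^2}$.
\end{enumerate}
\end{theorem}

\subsection{A priori estimates on the generator equation}\label{sec:apriori}

In this subsection and the next we work on the auxiliary torus $\T$ of side $20L$. We
fix $j$ and set
\[
\mu=L^{-2},\qquad K=L^{1/6},\qquad H=(F^\circ)^K,\qquad J=\int_\T H_j(v(x))\dd x .
\]
Let $G$ be given by Lemma~\ref{l:stream}. By \eqref{e:trunc},
\begin{equation}\label{e:HG}
\|H\|_{L^2(\gamma)}+\|G\|_{L^2(\gamma)}\lesssim1,\quad
\|H\|_\infty+\|G\|_\infty\lesssim K,\quad
\|F^\circ-H\|_{L^2(\gamma)}\lesssim K^{1-p/2}.
\end{equation}
For a non-empty configuration define
\[
r(\bx)=1+\max_{i,i'}|x_i-x_{i'}|,\qquad
V(\bx)=\frac1n\sum_{i\ne i'}\frac1{(1+|x_i-x_{i'}|)^2}.
\]
Note that $V\ge n/(2r^2)$ when $n\ge2$. Also $r\le C_0L$ on $\T$, where $C_0=20d$. We
use two energy densities and a norm:
\[
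e_f=|\nabla f|^2+\mu nf^2,\qquad \hat e_f=|\nabla f|^2+Vf^2,\qquad
\tn f^2=\int e_f\dd m .
\]
Let $\mathcal H$ be the space of $f=f^{\ge2}$ with $\tn f<\infty$.

\begin{lemma}\label{l:Hardy}
There is $\kappa_0(d)>0$ such that, uniformly in $\kappa\in[0,\kappa_0]$ and
$f\in\mathcal H$,
\[
\int r^\kappa\hat e_f\dd m\lesssim\int r^\kappa e_f\dd m .
\]
\end{lemma}

\begin{proof}
Apply \eqref{e:HS} to $r^{\kappa/2}f$ as a function of $x_i$, with $y=x_{i'}$. Sum
over $i\ne i'$ and divide by $n$. As $|\nabla r|^2\le2$ almost everywhere, we get
\[
\int r^\kappa Vf^2\dd m\lesssim\int r^\kappa e_f\dd m+\kappa^2\int r^{\kappa-2}f^2\dd m .
\]
Since $r^{-2}\le V$, the last term can be absorbed when $\kappa$ is small.
\end{proof}

The kernel of $J=J^{\ge2}$ is supported in $\{r\le3\}$, and $\|J\|\lesssim L^{d/2}$
because $v$ has finite range of dependence. So Lemma~\ref{l:Hardy} gives, for
$g\in\mathcal H$ and any bounded function $\zeta$ of the configuration,
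\begin{equation}\label{e:J}
|\langle\zeta g,J\rangle|\lesssim L^{d/2}\,\tn g\,\sup_{r\le3}|\zeta| .
\end{equation}
On $\Dom((\cN+S)^{1/2})$ consider the bounded bilinear form
\[
\cE(g,f)=\langle g,(S-\cB-\cA_H)f\rangle .
\]
Its symmetric part is $\frac12\int\nabla g\cdot\nabla f\dd m$.

\begin{lemma}\label{l:chi}
There is a translation invariant $\chi\in\mathcal H$ such that
\begin{equation}\label{e:chi}
\mu\langle g,(1+\cN)\chi\rangle+\cE(g,\chi)=\langle g,J\rangle
\qquad\text{for all }g\in\Dom((\cN+S)^{1/2}).
\end{equation}
It satisfies $\tn\chi\lesssim L^{d/2}$ and
\begin{equation}\label{e:chibounds}
\big\||\chi|+|D\chi|+\Upsilon(\chi)^{1/2}\big\|_\infty\lesssim K^2L^{3d/2+4},
\qquad\|(\cN+S)\chi\|\le L^C .
\end{equation}
\end{lemma}

\begin{proof}
The Lax--Milgram lemma gives a unique solution of \eqref{e:chi} in
$\Dom((\cN+S)^{1/2})$. By uniqueness it is translation invariant, so its first chaos
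kernel is constant. The operators $S$, $\cB$ and $\cA_H$ annihilate $1$ and $u(1)$.
Testing with these two functions shows that $\chi=\chi^{\ge2}$. Testing with $\chi$ and
using \eqref{e:J} gives $\tn\chi\lesssim L^{d/2}$.

Now take $g=(\chi-k)_+$ with $k=\|J\|_\infty/\mu$, so that $Dg=\one_{\chi>k}D\chi$. The
terms with $\cN$ and $S$ in \eqref{e:chi} are nonnegative. The term with $\cA_H$
vanishes by \eqref{e:stream}. So does
$\langle g,\cB\chi\rangle=\E[\one_{\chi>k}\int D\chi\,\fb D\chi]$. Hence
$\E(\chi-k)_+^2\le0$. The same argument applies to $-\chi$, and we get
$\|\chi\|_\infty\lesssim KL^{d+2}$.

For the derivative, let $\cK=\mu\cN+S-\cB$ and
$\lfloor f\rfloor=(2\mu|Df|^2+\Upsilon(f))^{1/2}$. We have $e^{-t\cK}=\Gamma(O_t)$,
where $O_t$ is a Fourier multiplier with $|O_t(k)|^2=e^{-t(2\mu+|k|^2)}$. Gaussian
integration by parts in Mehler's formula gives
\[
\Big|\int\phi(y)D_y\Gamma(O_t)f\dd y\Big|
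\le\big(\Gamma(O_t)f^2\big)^{1/2}\big\|(1-O_t^*O_t)^{-1/2}O_t^*\phi\big\|_{L^2}.
\]
Since $s/(e^{ts}-1)\le1/t$, it follows that
$\lfloor e^{-t\cK}f\rfloor^2\le t^{-1}e^{-t\cK}(f^2)$. Integrating in time,
\begin{equation}\label{e:smooth}
\big\|\lfloor(\lambda+\cK)^{-1}f\rfloor\big\|_{L^q(\P)}
\le(\pi/\lambda)^{1/2}\|f\|_{L^q(\P)},\qquad q=2,\infty .
\end{equation}
On the other hand, $|\cA_Hf|\le b\lfloor f\rfloor$, where $b\ge1$ is a constant multiple
of $KL^{d/2+1}$. With $\lambda=4\pi b^2$, the operator $\cA_H(\lambda+\cK)^{-1}$ has norm
at most $1/2$ on both $L^2$ and $L^\infty$.

Put $f_*=(\lambda-\mu)\chi+J$. Then $\chi=(\lambda+\cK)^{-1}(f_*+\cA_H\chi)$. Applying
$\cA_H$ and summing the Neumann series gives
$\|\cA_H\chi\|_\infty\le\|f_*\|_\infty\lesssim\lambda KL^{d+2}$. By \eqref{e:smooth},
\[
\lfloor\chi\rfloor\lesssim\lambda^{1/2}KL^{d+2}\lesssim K^2L^{3d/2+3}.
\]
As $|D\chi|\le L\lfloor\chi\rfloor$, this proves the first bound in \eqref{e:chibounds}.
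For the second, note that $\|(\mu+\cK)\chi\|=\|J+\cA_H\chi\|\le L^C$, and that on each
chaos $\cK$ is a Fourier multiplier with real part $\mu\cN+S$.
\end{proof}

\subsection{The commutator lemma}\label{sec:comm}

Let $\vartheta$ be smooth and nondecreasing, equal to $0$ on $(-\infty,0]$ and to $1$ on
$[1,\infty)$. For $20\le\ell\le L$ put
\[
\theta_\ell(x)=\prod_{k=1}^d\vartheta(\tfrac\ell2+x^k)\,\vartheta(\tfrac\ell2-x^k),
\qquad
w_\ell(\bx)=\ell^{-d}\int_\T\prod_i\theta_\ell(x_i-z)\dd z .
\]
The function $\theta_\ell$ is supported in $\Lambda_\ell$ and equals $1$ on
$\Lambda_{\ell-2}$. Uniformly in $n\ge1$,
\begin{equation}\label{e:w}
0\le w_\ell\le\one_{r\le d\ell},\qquad 1-w_\ell\lesssim r/\ell,\qquad
\sum_i|\nabla_iw_\ell|\lesssim1/\ell .
\end{equation}
Only the last bound needs an argument. The function $w_\ell$ is a product over the $d$
coordinates of factors $\ell^{-1}\int\pi_+(s)\pi_-(s)\dd s\le1$, where
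$\pi_\pm(s)=\prod_i\vartheta(\frac\ell2\pm(t_i-s))$ and $t_i$ is the relevant coordinate of
$x_i$. Both $\pi_\pm$ are monotone with values in $[0,1]$, and
$\sum_i|\partial_{t_i}\pi_\pm|=|\pi_\pm'|$. So each coordinate contributes at most
$2/\ell$.

For $f\in\mathcal H$ define
\[
Q_\ell(f)^2=\int\frac r\ell\,\one_{r\le C_0\ell}\;\hat e_f\dd m .
\]

\begin{lemma}[Commutator Lemma]\label{l:comm}
For $f,g\in\mathcal H$ and $20\le\ell\le L$,
\[
|\cE(g,w_\ell f)-\cE(w_\ell g,f)|
\lesssim Q_\ell(f)Q_\ell(g)+K\ell^{-1/5}\,\tn f\,\tn g .
\]
\end{lemma}

\begin{proof}
Write $w=w_\ell$, $\theta_z=\theta_\ell(\cdot-z)$ and $\Gamma_z=\Gamma(\theta_z)$. Then
$wf=\ell^{-d}\int\Gamma_zf\dd z$.

\medskip\noindent\emph{Step 1: The linear part.}
By \eqref{e:onebody}, the contribution of $S-\cB$ is bounded by the sum over $i$ and the
integral against $|\Psi|(\mathrm dy)\dd m$ of
\[
|w(\bx')-w(\bx)|\,|\nabla_ig(\bx)|\,|\nabla_if(\bx')|
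+|\nabla_ig(\bx)|\,|(f\nabla_iw)(\bx')|
+|(g\nabla_iw)(\bx)|\,|\nabla_if(\bx')| ,
\]
where $\bx'=\bx^{i,y}$. The numbers $r(\bx)$ and $r(\bx')$ are comparable, and the
expression vanishes unless both are at most $C_0\ell$. By \eqref{e:w},
$|w(\bx')-w(\bx)|\lesssim\ell^{-1}$ and $\sum_i|\nabla_iw|^2\lesssim\ell^{-2}$. Apply
Cauchy--Schwarz, with weights $r^{\pm1/2}$ in the last two terms, and use $r^{-1}\le rV$.
This gives the bound $Q_\ell(f)Q_\ell(g)$.

\medskip\noindent\emph{Step 2: Reduction to a boundary layer.}
Let $k(y,y')=\rho(y)\nabla\rho(y')-\rho(y')\nabla\rho(y)$. By \eqref{e:stream}, the
contribution of $\cA_H$ is, up to sign, $\ell^{-d}$ times the integral over $z,x,y,y'$ of
\[
k(x-y,x-y')\cdot\E\Big[G(v(x))\Big(\theta_z(y)\,(\Gamma_zD_yf)\,D_{y'}g
-\theta_z(y')\,(D_yf)\,\Gamma_zD_{y'}g\Big)\Big].
\]
Only $y,y'$ in the ball $B=B(x,1)$ matter. If $\theta_z=0$ on $B$, the integrand vanishes.
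It also vanishes if $\theta_z=1$ on $B$, because then the self-adjoint operator $\Gamma_z$
commutes with multiplication by $G(v(x))$. So we may assume that
$x-z\in\Lambda_{\ell+2}\setminus\Lambda_{\ell-4}$. We write
\[
\operatorname{Av}[\,\cdot\,]
=\ell^{-d}\iint_{x-z\in\Lambda_{\ell+2}\setminus\Lambda_{\ell-4}}\;\cdot\;\dd x\dd z .
\]

For such $(x,z)$, the cube $\Lambda=z+\Lambda_{\ell+4}$ contains $B$ and the support of
$\theta_z$. Let $\Pi=\Gamma(\one_\Lambda)$. The variable $G(v(x))\Gamma_zD_yf$ is local in
$\Lambda$, and $\Gamma_z=\Gamma_z\Pi$. Since the claimed bound is symmetric in $f$ and $g$,
it suffices to estimate $\operatorname{Av}[\iint_{B\times B}\mathcal I\dd y\dd y']$, where
\[
\mathcal I=\big|\E\big[G(v(x))\,(\Gamma_z\Pi D_yf)\,\Pi D_{y'}g\big]\big| .
\]

\medskip\noindent\emph{Step 3: Separating the part independent of $v(x)$.}
Some coordinate of $x-z$ exceeds $\ell/2-2$ in modulus. Move $B$ outwards by $6$ along the
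first such coordinate. This gives a unit ball $B'$ which is \emph{disjoint from} $\Lambda$,
and $B\cup B'\subset U=B(x,7)\subset z+\Lambda_{\ell+16}$. With
$\Pi_0=\Gamma(\one_{B^c})$, set
\[
Y_f=\frac1{|B'|}\int_{B'}\Pi D_yf\dd y,\qquad X_f=\Pi_0Y_f,
\]
and
\begin{equation}\label{e:Z}
Z_f(y)=\Pi D_yf-X_f=(\Pi D_yf-Y_f)+(1-\Pi_0)Y_f .
\end{equation}
Both $X_f$ and $\Gamma_zX_f$ are independent of the noise in $B$.

For a configuration, let $n_{\rm out}$ be the number of its points outside $B$. Let
$r_{\rm out}$ be the value of $r$ on these points together with $x$. Put
$\fm=(r_{\rm out}/(1+n_{\rm out}))^{1/2}$. The space $L^2(\P)$ is the tensor product of the
spaces generated by the noise in $B$ and in $B^c$. Multiplication by $G(v(x))$ acts on the
first factor, while multiplication of kernels by $\fm$ acts on the second. So they commute.
Also $\fm$ commutes with the contraction $\Gamma_z$.

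Insert $\Pi D_yf=X_f+Z_f(y)$ in $\mathcal I$, and likewise for $g$. The term containing
$X_f$ and $X_g$ vanishes, because $G(v(x))$ is centred and independent of them. In the two
mixed terms, independence brings out the factor $\|G\|_{L^2(\gamma)}$. By \eqref{e:HG},
\[
\mathcal I\lesssim\|\fm^{-1}X_f\|\,\|\fm Z_g(y')\|+\|\fm Z_f(y)\|\,\|\fm^{-1}X_g\|
+K\|Z_f(y)\|\,\|Z_g(y')\| .
\]
By Cauchy--Schwarz, the lemma follows from the three bounds
\begin{align}
\av{\|\fm^{-1}X_f\|^2}&\lesssim Q_\ell(f)^2,\label{e:b1}\\
\av{\int_B\|\fm Z_f(y)\|^2\dd y}&\lesssim Q_\ell(f)^2,\label{e:b2}\\
\av{\int_B\|Z_f(y)\|^2\dd y}&\lesssim\ell^{-1/5}\tn f^2.\label{e:b3}
\end{align}

\medskip\noindent\emph{Step 4: Two geometric estimates.}
For every configuration $\bx$,
\begin{align}
\av{\one\{x_i\in U,\ \bx\setminus x_i\subset\Lambda\}}
&\lesssim\ell^{-1}\one_{r\le C_0\ell}\qquad\text{for each }i,\label{e:g1}\\
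\av{\sum_i\one\{x_i\in B',\ \bx\setminus x_i\subset\Lambda\}}
&\lesssim\ell^{-1}\one_{r\le C_0\ell}.\label{e:g2}
\end{align}
In both cases the events force $\bx\subset z+\Lambda_{\ell+16}$, hence $r\le C_0\ell$. In
\eqref{e:g1}, $x$ lies within distance $7$ of $x_i$, and given $x$ the admissible $z$ have
volume $O(\ell^{d-1})$.

The point of \eqref{e:g2} is that the sum costs no factor $n$. Given $z$, the index $i$ must
be the only one with $x_i\notin\Lambda$, so $x$ is confined to a set of bounded volume.
Moreover, $z$ must satisfy $\bx\subset z+\Lambda_{\ell+16}$ and
$\bx\not\subset z+\Lambda_{\ell+4}$. Such $z$ form the difference of two nested rectangles,
whose sides are at most $\ell+16$ and differ by at most $12$. Its volume is $O(\ell^{d-1})$.

\medskip\noindent\emph{Step 5: Proof of \eqref{e:b1}--\eqref{e:b3}.}
We use Jensen's inequality for $Y_f$, together with \eqref{e:Dkernel}. If $x_i\in U$, then
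$r_{\rm out}(\bx\setminus x_i)$ is comparable to $r(\bx)$. So
\[
r(\bx)/n\lesssim\fm^2(\bx\setminus x_i)\lesssim r(\bx).
\]
By \eqref{e:g2}, the left-hand side of \eqref{e:b1} is at most a constant times
$\ell^{-1}\int\one_{r\le C_0\ell}\,(n/r)f^2\dd m$. Since $n/r\le2rV$, this proves
\eqref{e:b1}.

For the first term in \eqref{e:Z}, the Poincar\'e inequality for Hilbert space valued
functions on $U$ gives
\[
\int_B\|\fm(\Pi D_yf-Y_f)\|^2\dd y\lesssim\int_U\|\fm\Pi\nabla_yD_yf\|^2\dd y .
\]
By \eqref{e:g1}, this contributes
$\ell^{-1}\int\one_{r\le C_0\ell}\,r|\nabla f|^2\dd m$ to \eqref{e:b2}. The same argument
without $\fm$ gives a contribution $\ell^{-1}\tn f^2$ to \eqref{e:b3}.

In the second term of \eqref{e:Z}, the operator $1-\Pi_0$ keeps only those configurations
$\bx\setminus x_i$ that have $n_{\rm in}\ge1$ points in $B$. For these,
$n=1+n_{\rm in}+n_{\rm out}\le2n_{\rm in}(1+n_{\rm out})$. When $x_i\in B'$ it follows that
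\[
\fm^2(\bx\setminus x_i)\lesssim\frac{r(\bx)}n\,\#\{i'\ne i:|x_i-x_{i'}|\le8\}.
\]
The sum of the right-hand side over $i$ is at most a constant times $rV$. With \eqref{e:g1},
this completes the proof of \eqref{e:b2}.

It remains to bound $\mathcal J=\operatorname{Av}[\|(1-\Pi_0)Y_f\|^2]$. By orthogonality we
may assume that $f$ lies in a single chaos, of order $n$. First, \eqref{e:g2} and
Lemma~\ref{l:Hardy} give
\[
\mathcal J\lesssim\ell^{-1}\int\one_{r\le C_0\ell}f^2\dd m
\lesssim\frac\ell n\int Vf^2\dd m\lesssim\frac\ell n\tn f^2 .
\]
Second, use \eqref{e:g1}, and then \eqref{e:HS} in the variable $x_i$ with $E$ a union of
$n-1$ balls of radius $8$:
\[
\mathcal J\lesssim\ell^{-1}\sum_i\int
\one\{\operatorname{dist}(x_i,\bx\setminus x_i)\le8\}f^2\dd m
\lesssim\frac{n^{2/d}}\ell\tn f^2 .
\]
As $d\ge3$, the smaller of the two factors is at most
$(\ell/n)^{2/5}(n^{2/3}/\ell)^{3/5}=\ell^{-1/5}$. This proves \eqref{e:b3}.
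\end{proof}

We deduce that the energy of $\chi$ is carried by configurations of diameter much smaller than
$L$.

\begin{proposition}\label{p:weighted}
There is $\kappa\in(0,1/10]$, independent of $L$, such that
\[
\int(r/L)^\kappa\,\hat e_\chi\dd m\lesssim L^{d-\kappa/6}.
\]
\end{proposition}

\begin{proof}
Let $w=w_\ell$. Splitting $\cE$ into its symmetric and skew-symmetric parts,
\[
2\cE((1-w)\chi,\chi)=\int(1-w)|\nabla\chi|^2\dd m-\int\chi\nabla w\cdot\nabla\chi\dd m
+\cE(\chi,w\chi)-\cE(w\chi,\chi).
\]
The second integral is $O(Q_\ell(\chi)^2)$, by \eqref{e:w} and
$|\chi||\nabla\chi|\le r\hat e_\chi$. Take $g=(1-w)\chi$ in \eqref{e:chi}. By \eqref{e:J} and
\eqref{e:w}, the right-hand side there is $O(\ell^{-1}L^d)$. Lemma~\ref{l:comm} then gives
\[
\int\one_{r>C_0\ell}\,e_\chi\dd m\lesssim Q_\ell(\chi)^2+K\ell^{-1/5}L^d .
\]
Let $\kappa\le\kappa_0\wedge\frac1{10}$. Integrate this inequality against
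$\ell^{\kappa-1}\dd\ell$ over $[L_0,L]$, where $L_0=K^5=L^{5/6}$. Since $r\le C_0L$,
\[
\int_{L_0}^L\one_{r>C_0\ell}\,\ell^{\kappa-1}\dd\ell\ge\frac{r^\kappa/C_0-L_0^\kappa}\kappa .
\]
For the terms on the right,
\[
\int_{r/C_0}^\infty r\ell^{\kappa-2}\dd\ell\le2C_0r^\kappa,\qquad
K\int_{L_0}^\infty\ell^{\kappa-6/5}\dd\ell\le10L_0^\kappa .
\]
Using Lemma~\ref{l:Hardy} and $\tn\chi^2\lesssim L^d$, we obtain
\[
\int r^\kappa e_\chi\dd m\le C_1\kappa\int r^\kappa e_\chi\dd m+C_1L_0^\kappa L^d ,
\]
with $C_1$ independent of $\kappa$ and $L$. Choose $\kappa\le1/(2C_1)$, absorb the first term
on the right, and apply Lemma~\ref{l:Hardy} once more.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:FD}}\label{sec:FD}

The next lemma transfers estimates from the auxiliary torus $\T$ to $\X_\eps$.

\begin{lemma}\label{l:transfer}
There is $\eps_0(d)>0$ such that the following holds when $\eps L\le\eps_0$. Let $R=R^{\ge2}$
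be local in $\Lambda_{2L}$, and let $\psi\in\sS(\X_\eps)$. Then
\begin{equation}\label{e:H-1}
\|R[\psi]\|_{-1}\lesssim L^{1+d/2}\|R\|\,\|\psi\|_{L^2}.
\end{equation}
Assume in addition that on $\T$ one has
$|\langle g,R[1]\rangle|\le\delta L^{d/2}\tn g$ for all $g\in\mathcal H$. Then
\begin{equation}\label{e:transfer}
\|R[\psi]\|_{-1}\lesssim\delta\|\psi\|_{L^2}+L^{2+d/2}\|R\|\,\|\nabla\psi\|_{L^2}.
\end{equation}
\end{lemma}

\begin{proof}
By duality it suffices to test against functions $g=g^{\ge2}$ on $\X_\eps$ with finite chaos
expansion and $\|g\|_1<\infty$. We first claim that
\begin{equation}\label{e:poinc}
A:=\int\one_{r\le C_0L}\,ng^2\dd m\lesssim L^2\|g\|_1^2 .
\end{equation}
Given $\bx\setminus x_i$, the set of $x_i$ with $r(\bx)\le C_0L$ has volume $O(L^d)$. It is
empty unless $r(\bx\setminus x_i)\le C_0L$. If $r(\bx)>C_0L$, at most two indices $i$ satisfy
the latter condition. So \eqref{e:HS}, applied in each variable, gives
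\[
A\lesssim L^2\int|\nabla g|^2\dd m+(\eps L)^2\big(A+2\|g\|^2\big).
\]
This proves \eqref{e:poinc} if $\eps_0$ is small. The kernel of $R[\psi]$ is supported in
$\{r\le C_0L\}$, so \eqref{e:H-1} follows from \eqref{e:poinc} and \eqref{e:range}.

For $r(\bx)\le C_0L$, let $\bar x$ be the barycentre of $\bx$. It is well defined on the large
torus too, if $\eps_0$ is small. Write
\[
R[\psi](\bx)=\psi(\bar x)\int R(\bx-z)\dd z+\int\big(\psi(z)-\psi(\bar x)\big)R(\bx-z)\dd z .
\]
By Cauchy--Schwarz in $z$ and a translation, the squared norm of the second term is at most a
constant times
\[
L^d\int R(\bx)^2\int|\psi(z)-\psi(z+\bar x)|^2\dd z\dd m
\lesssim L^{d+2}\|R\|^2\|\nabla\psi\|_{L^2}^2 .
\]
With \eqref{e:poinc}, this accounts for the last term in \eqref{e:transfer}.

The scalar product of the first term with $g$ equals $\int\bar gR\dd m$, where
\[
\bar g(\bx)=\zeta(\bx)\int\psi(z)\,g(\bx-\bar x+z)\dd z .
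\]
Here $\zeta$ is a function of the sup-norm diameter of $\bx$, with values in $[0,1]$. It
equals $1$ for diameters up to $2L$ and $0$ from $3L$ on, and $|\nabla\zeta|\lesssim L^{-1}$.
The kernel $\bar g$ is translation invariant and vanishes for diameters above $3L$, so it
defines a kernel on $\T$. The map $\bx\mapsto\bx-\bar x$ is an orthogonal projection. Hence
Cauchy--Schwarz in $z$ and \eqref{e:poinc} give
\[
\tn{\bar g}^2\lesssim|\T|\,\|\psi\|_{L^2}^2
\int\one_{r\le C_0L}\big(|\nabla g|^2+\mu ng^2\big)\dd m
\lesssim|\T|\,\|\psi\|_{L^2}^2\|g\|_1^2 .
\]
By translation invariance, $\int\bar gR\dd m=|\T|^{-1}\langle\bar g,R[1]\rangle$, the scalar
product being taken on $\T$. By assumption this is $O(\delta\|\psi\|_{L^2}\|g\|_1)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:FD}]
Let $\chi$ be given by Lemma~\ref{l:chi}, and set
\[
h=h_j=L^{-d}\,\Gamma(\theta_L)\chi .
\]
Then $h=h^{\ge2}$ is local in $\Lambda_L$. As $\chi$ is translation invariant, $h[1]=w_L\chi$
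on $\T$.

We have $Dh=L^{-d}\theta_L\Gamma(\theta_L)D\chi$, and $\Gamma(\theta_L)$ is Markov. So
\eqref{e:chibounds} gives
\begin{equation}\label{e:hbound}
\big\||h|+|Dh|+\Upsilon(h)^{1/2}\big\|_\infty\lesssim K^2L^{d/2+4}.
\end{equation}
The function $\Theta=\prod_i\theta_L(x_i)$ satisfies $|\nabla\Theta|^2+|\Delta\Theta|\lesssim n$.
Hence $\|(\cN+S)h\|\lesssim\|(\cN+S)\chi\|\le L^C$. Thus $h\in\cC$, and (a) follows from
\eqref{e:Acrude}.

For (b), the terms $F_j^\circ(v(0))$ and $(-S+\cB)h$ have no component in the chaoses of order
$0$ and $1$. By skew-symmetry, $\E\cA_{F^\circ}h=0$. Let $\phi\in C_c^\infty(\R^d)$ equal $1$
on $\Lambda_{L+10}$. Then $\cA_{F^\circ}u(\phi)$ is independent of the centred variable $h$, so
\[
\int k_j=\langle u(\phi),\cA_{F^\circ}h\rangle=-\langle\cA_{F^\circ}u(\phi),h\rangle=0 .
\]

For (c), write $R_j=R'+R''$ with $R'=H_j(v(0))+(-S+\cB+\cA_H)h$. Let $g\in\mathcal H$ and
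$w=w_L$. By \eqref{e:chi}, tested with $wg$,
\begin{align*}
\langle g,R'[1]\rangle&=\langle g,J\rangle-\cE(g,w\chi)\\
&=\langle(1-w)g,J\rangle+\mu\langle wg,(1+\cN)\chi\rangle
+\big(\cE(wg,\chi)-\cE(g,w\chi)\big).
\end{align*}
We have $\mu n\le2(r/L)^2V$ and $r\le C_0L$. So Proposition~\ref{p:weighted} gives
\[
\mu\int n\chi^2\dd m+Q_L(\chi)^2\lesssim L^{d-\kappa/6}.
\]
Also $Q_L(g)\lesssim\tn g$ by Lemma~\ref{l:Hardy}. Using \eqref{e:J} and Lemma~\ref{l:comm}, we
get
\[
|\langle g,R'[1]\rangle|\lesssim\big(L^{-1}+L^{-\kappa/12}+L^{-1/30}\big)L^{d/2}\tn g .
\]

The other part is $R''=(F^\circ-H)_j(v(0))+\cA_{F^\circ-H}h$. By \eqref{e:Acrude}, \eqref{e:HG}
and \eqref{e:hbound}, $\|R''\|\lesssim K^{3-p/2}L^{d+4}$. Since $\|g\|\le L\tn g$,
\[
|\langle g,R''[1]\rangle|\le|\T|\,\|R''\|\,\|g\|
\lesssim K^{3-p/2}L^{2d+5}\tn g\le L^{d/2-1}\tn g .
\]
The last step needs $p\ge18d+78$, which holds for $p=50d$ and $d\ge3$. Now (c) follows from
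Lemma~\ref{l:transfer} applied to $R_j^{\ge2}$, with $\beta=\kappa/12$.
\end{proof}

\subsection{The diffusivity}\label{sec:diff}

For $\phi\in\sS(\X)$ let $\phi^\eps(x)=\eps^{d/2}\phi(\eps x)$. This scaling preserves the $L^2$
norm. Put $\psi_j=\rho*(\partial_j\phi)^\eps$ and define the corrected observable
\begin{equation}\label{e:Phi}
\Phi(\phi)=u(\phi^\eps)-\eps\sum_jh_j[\psi_j].
\end{equation}
We set $\cL(h[\psi])=(\cL h)[\psi]$, which agrees with \eqref{e:gen} when $\psi$ has compact
support. By \eqref{e:range},
\begin{equation}\label{e:Phiclose}
\|\Phi(\phi)-u(\phi^\eps)\|\lesssim L^C\eps .
\end{equation}

\begin{proposition}\label{p:diff}
There is a symmetric matrix $\Deff\ge I$, depending only on $d,\rho,F$ and satisfying
Theorem~\ref{thm:main}(iii), with the following property. Let $\eps L\le\eps_0$ and
$\delta=L^{-\beta}+L^C\eps$. Uniformly for $\phi$ in bounded subsets of $\sS(\X)$,
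\begin{gather}
\eps^{-2}\cL\Phi(\phi)=u\big((\tfrac12\nabla\cdot\Deff\nabla\phi)^\eps\big)+E_1+\eps^{-1}E_2,
\qquad\|E_1\|+\|E_2\|_{-1}\lesssim\delta,\label{e:drift}\\
\Big\|\eps^{-2}\Upsilon(\Phi(\phi))-\int\nabla\phi\cdot\Deff\nabla\phi\Big\|
\lesssim\delta.\label{e:QV}
\end{gather}
Here $E_1$ and $E_2$ are continuous linear functions of $\phi$ with values in $L^2(\P)$.
\end{proposition}

\begin{proof}
\emph{Step 1: Drift and noise at fixed $L$.}
By \eqref{e:gen},
\[
\cL\Phi(\phi)=\tfrac12\eps^2u((\Delta\phi)^\eps)+u(\fb\phi^\eps)-\eps\sum_jR_j[\psi_j],
\]
and $\|\fb\phi^\eps\|_{L^2}\lesssim\eps^3$. The first chaos part of $R_j[\psi_j]$ is
$u(k_j*\psi_j)$. Let $M_{ij}=\int y^ik_j(y)\dd y$. Since $\int k_j=0$, Taylor's formula gives
\[
\Big\|k_j*\psi_j+\eps\sum_iM_{ij}(\partial_i\partial_j\phi)^\eps\Big\|_{L^2}\lesssim L^C\eps^2 .
\]
With $D^L=I+M+M^\top$ and $E_2=-\sum_jR_j^{\ge2}[\psi_j]$, we obtain
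\begin{equation}\label{e:driftL}
\eps^{-2}\cL\Phi(\phi)=u\big((\tfrac12\nabla\cdot D^L\nabla\phi)^\eps\big)+E_1'+\eps^{-1}E_2 .
\end{equation}
Here $E_1'$ is in the first chaos and $\|E_1'\|\lesssim L^C\eps$. By Theorem~\ref{thm:FD}(c),
$\|E_2\|_{-1}\lesssim\delta$.

Define the centred stationary vector fields
$\omega_j^L(x)=\int\tau_{x-y}\nabla_yD_yh_j\dd y$. For any $\psi$,
\[
\nabla_xD_xh_j[\psi]-\psi(x)\omega^L_j(x)
=\int\big(\psi(x-y)-\psi(x)\big)\tau_{x-y}\nabla_yD_yh_j\dd y ,
\]
and therefore
\begin{equation}\label{e:omega}
\E\int\big|\nabla_xD_xh_j[\psi]-\psi(x)\omega^L_j(x)\big|^2\dd x\le L^C\|\nabla\psi\|_{L^2}^2 .
\end{equation}
Let $\Sigma^L_{ij}=\one_{i=j}+\E[\omega^L_i(0)\cdot\omega^L_j(0)]$. Then
\begin{equation}\label{e:QVL}
\eps^{-2}\E\Upsilon(\Phi(\phi))=\int\nabla\phi\cdot\Sigma^L\nabla\phi+O(L^C\eps).
\end{equation}
Partition $\X_\eps$ into equal cubes $q$ of side between $1$ and $2$. The contribution of $q$ to
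$\eps^{-2}\Upsilon(\Phi(\phi))$ is local in $q+\Lambda_{2L}$. By Theorem~\ref{thm:FD}(a), it is
bounded by $L^C\sup_{q+\Lambda_{2L}}|(\nabla\phi)^\eps|^2$. Hence
\begin{equation}\label{e:var}
\operatorname{Var}\big(\eps^{-2}\Upsilon(\Phi(\phi))\big)\lesssim L^C\eps^d .
\end{equation}

\medskip\noindent\emph{Step 2: The limit $L\to\infty$.}
The matrices $D^L$ and $\Sigma^L$ are defined by local functions, so they do not depend on $\eps$
or $\X$. In Steps 2 and 3 we may therefore take $\X=\R^d$ and $\phi\in C_c^\infty$ with
$\|\phi\|_{L^2}=1$. Recall that $\langle f,Sf\rangle=-\langle f,\cL f\rangle$ for $f\in\cC$.

Let $L\le L'\le2L$ and $f=(h_j^L-h_j^{L'})[\phi^\eps]$, the superscript indicating the scale.
Then $\cL f=(R_j^L-R_j^{L'})[\phi^\eps]$ and $f=f^{\ge2}$. So Theorem~\ref{thm:FD}(c) gives
$\langle f,Sf\rangle\lesssim\delta\|f\|_1$. By \eqref{e:omega}, both $\langle f,Sf\rangle$ and
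$\|f\|_1^2$ converge to $\frac12\|\omega_j^L(0)-\omega_j^{L'}(0)\|^2$ as $\eps\to0$. Hence
\[
\|\omega_j^L(0)-\omega_j^{L'}(0)\|\lesssim L^{-\beta}.
\]
So $\omega^L_j(0)$ converges in $L^2(\P)$ to some $\omega_j$, at rate $L^{-\beta}$. We define
\[
(\Deff)_{ij}=\one_{i=j}+\E[\omega_i\cdot\omega_j].
\]
Then $\Deff\ge I$ and $|\Sigma^L-\Deff|\lesssim L^{-\beta}$.

Next insert \eqref{e:driftL} and \eqref{e:QVL} in the identity
$\E\Upsilon(\Phi)=-2\langle\Phi,\cL\Phi\rangle$. This gives
\[
\int\nabla\phi\cdot(\Sigma^L-D^L)\nabla\phi=2\sum_j\langle h_j[\psi_j],E_2\rangle+O(L^C\eps).
\]
By \eqref{e:omega}, $\limsup_{\eps\to0}\|h_j[\psi_j]\|_1\lesssim1$ uniformly in $L$. Letting
$\eps\to0$ shows that the left-hand side is $O(L^{-\beta})$. Apply this to finitely many $\phi$
for which the matrices $\int\nabla\phi\otimes\nabla\phi$ span the symmetric matrices. We get
$|D^L-\Deff|\lesssim L^{-\beta}$. Together with \eqref{e:driftL}, \eqref{e:QVL} and
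\eqref{e:var}, this proves \eqref{e:drift} and \eqref{e:QV}.

\medskip\noindent\emph{Step 3: Strict enhancement.}
For $e\in\R^d$ write $h_e=\sum_je_jh_j$, and define $R_e$, $\omega_e^L$ and $\omega_e$ in the
same way. Then $e\cdot\Deff e=|e|^2+\|\omega_e\|^2$.

Suppose that $e\cdot F^\circ=0$. Then $\cL h_e=R_e$. The first argument of Step 2, applied to
$f=h_e[\phi^\eps]$, gives $\|\omega^L_e(0)\|\lesssim L^{-\beta}$. So $\omega_e=0$.

Conversely, suppose that $\omega_e=0$, and let $f=e\cdot F^\circ(v(0))$. Let $g=g_*(v(0))$, where
$g_*$ is a function in $C_c^\infty(\R)$ minus its projection on the affine functions in
$L^2(\gamma)$. Then $g=g^{\ge2}\in\cC$, and
\[
\langle g[\phi^\eps],f[\phi^\eps]\rangle
=\langle g[\phi^\eps],R_e^{\ge2}[\phi^\eps]\rangle
-\langle(\cL^*g)^{\ge2}[\phi^\eps],h_e[\phi^\eps]\rangle .
\]
The norms $\|g[\phi^\eps]\|_1$ and $\|(\cL^*g)^{\ge2}[\phi^\eps]\|_{-1}$ are bounded by a constant
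$C_g$ independent of $\eps$ and $L$. This follows from \eqref{e:range} and \eqref{e:H-1}, used at
the fixed scale $L_*$. Letting $\eps\to0$,
\[
\Big|\int\E[g\,\tau_zf]\dd z\Big|\lesssim C_g\big(L^{-\beta}+\|\omega^L_e(0)\|\big).
\]
Now let $L\to\infty$, and then $g_*\to e\cdot F^\circ$ in $L^2(\gamma)$. Writing
$f=\sum_{n\ge2}c_nI_n(\rho^{\otimes n})$, we obtain
\[
0=\int\E[f\,\tau_zf]\dd z=\sum_{n\ge2}n!\,c_n^2\int(\rho*\rho)^n .
\]
The last integral is a positive multiple of the $n$-fold convolution of $|\hat\rho|^2$ evaluated
at $0$. It is strictly positive, since $\hat\rho$ is continuous and $\hat\rho(0)\ne0$. So all
$c_n$ vanish, and $e\cdot F^\circ=0$ almost everywhere.
\end{proof}

\section{Convergence to the renormalised SHE}\label{sec:conv}

We now return to the dynamics. In this section $u_t$ denotes a stationary solution seen in the
moving frame, so that $\eta^\eps_t(\phi)=u_{t/\eps^2}(\phi^\eps)$.

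\subsection{Tightness}

We need It\^o's formula on $\cC$ and the It\^o trick of \cite{GJ}. In this subsection we only
assume $F\in L^2(\gamma;\R^d)$.

\begin{lemma}\label{l:Ito}
\begin{enumerate}
\item[(a)] For $f\in\cC$, the process $f(u_t)-f(u_0)-\int_0^t\cL f(u_s)\dd s$ has a version which
is a continuous martingale with quadratic variation $\int_0^t\Upsilon(f)(u_s)\dd s$.
\item[(b)] If $s\mapsto f_s\in L^2(\P)$ is continuous, then
\[
\bE\sup_{t\le T}\Big|\eps^{-1}\int_0^tf_s(u_{s/\eps^2})\dd s\Big|^2
\lesssim\int_0^T\|f_s\|_{-1}^2\dd s .
\]
\item[(c)] If $f$ has a chaos expansion of degree at most $n$, then for $0\le s\le t\le T$,
\[
\Big\|\eps^{-1}\int_s^tf(u_{s'/\eps^2})\dd s'\Big\|_{L^4(\bP)}
\le C_{n,T}|t-s|^{1/2}\|f\|_{-1}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
For cylinder polynomials, (a) is It\^o's formula. A function $f\in\cC$ is the limit, in the graph
norm of $\cN+S$, of cylinder polynomials $f^k$ that are local in a fixed cube. Then
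$\cL f^k\to\cL f$ in $L^1(\P)$ and $\E\Upsilon(f^k-f)\to0$. This proves (a).

For a cylinder polynomial $g$, add the It\^o formulas for $u$ and for its time reversal. Since
$\cL+\cL^*=-2S$, this expresses $2\int_s^tSg(u_{s'})\dd s'$ as the sum of a forward and a backward
martingale increment. Each has quadratic variation $\int_s^t\Upsilon(g)(u_{s'})\dd s'$. By density
this extends to $g\in\Dom(S)$.

Take $g_s=(\eps^2+S)^{-1}f_s$. Then $f_s=\eps^2g_s+Sg_s$ and
$\eps^2\|g_s\|^2+\frac12\E\Upsilon(g_s)=\|f_s\|_{-1}^2$. For piecewise constant $f_s$, (b) follows
from Doob's inequality for the term $Sg_s$ and from Cauchy--Schwarz for the term $\eps^2g_s$. The
general case follows by approximation. For (c), use instead the Burkholder--Davis--Gundy inequality
and Gaussian hypercontractivity.
\end{proof}

\begin{proposition}\label{p:tight}
If $F\in L^2(\gamma;\R^d)$, then $\eta^\eps$ is tight in $C([0,T],\sS'(\X))$ as $\eps\to0$.
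\end{proposition}

\begin{proof}
By Mitoma's criterion \cite{Mit}, it suffices to prove that $\eta^\eps(\phi)$ is tight in
$C([0,T])$ for each $\phi\in\sS$. The law of $\eta^\eps_0(\phi)$ does not depend on $\eps$. The
increment $\eta^\eps_t(\phi)-\eta^\eps_0(\phi)$ is the sum of a Brownian motion of variance
$\|\nabla\phi\|_{L^2}^2$ and
\[
\int_0^tu_{s/\eps^2}\big(\tfrac12(\Delta\phi)^\eps+\eps^{-2}\fb\phi^\eps\big)\dd s
-\eps^{-1}\int_0^t\sum_jF^\circ_j(v(0))[\psi_j](u_{s/\eps^2})\dd s .
\]
The first integrand is bounded in $L^2(\bP)$, so the first integral is tight.

In the second, split $F^\circ$ into its Hermite expansion up to degree $n$ and a remainder $F^{>n}$.
We use \eqref{e:H-1} at the fixed scale $L_*$. The polynomial part is then tight, by
Lemma~\ref{l:Ito}(c) and Kolmogorov's criterion. By Lemma~\ref{l:Ito}(b), the supremum in time of
the remaining part has $L^2(\bP)$ norm $O(\|F^{>n}\|_{L^2(\gamma)})$, uniformly in $\eps$. This
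tends to $0$ as $n\to\infty$, and tightness follows.
\end{proof}

\subsection{Convergence}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:nonstat}]
Part (iii) is contained in Proposition~\ref{p:diff}. Let $C$ be the exponent in that proposition,
taken large enough for \eqref{e:Phiclose} as well. Choose $L=\eps^{-1/(C+\beta)}$. For small $\eps$
we then have $L\ge L_*$, $\eps L\le\eps_0$ and
\[
\delta=2\eps^\alpha,\qquad\alpha=\frac\beta{C+\beta}.
\]

Fix $s\le t$ and put $\phi_a=P_{t-a}\phi$ for $a\in[s,t]$. These functions and their derivatives in
$a$ form a bounded subset of $\sS$. Apply Lemma~\ref{l:Ito}(a) to each $\tau_zh_j$ in \eqref{e:Phi},
use the product rule, and integrate in $z$. This gives
\[
\Phi(\phi_t)(u_{t/\eps^2})-\Phi(\phi_s)(u_{s/\eps^2})
=\int_s^t\big(\Phi(\partial_a\phi_a)+\eps^{-2}\cL\Phi(\phi_a)\big)(u_{a/\eps^2})\dd a
+\mathcal M_t .
\]
Here $\mathcal M$ is a continuous martingale with $\mathcal M_s=0$ and
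$\mathrm d\langle\mathcal M\rangle_a=\eps^{-2}\Upsilon(\Phi(\phi_a))(u_{a/\eps^2})\dd a$.

Since $\partial_a\phi_a=-\frac12\nabla\cdot\Deff\nabla\phi_a$, the leading terms in the integrand
cancel, by \eqref{e:Phiclose} and \eqref{e:drift}. The term $\eps^{-1}E_2$ is controlled by
Lemma~\ref{l:Ito}(b). The other errors are $O(\delta)$ in $L^2(\P)$. Hence
\begin{equation}\label{e:martapprox}
\big\|\eta^\eps_t(\phi)-\eta^\eps_s(P_{t-s}\phi)-\mathcal M_t\big\|_{L^2(\bP)}\lesssim\eps^\alpha .
\end{equation}

Let $\nu_a=\int\nabla\phi_a\cdot\Deff\nabla\phi_a$, so that
$\int_s^t\nu_a\dd a=\|\phi\|_{L^2}^2-\|P_{t-s}\phi\|_{L^2}^2$. The process
$a\mapsto\exp(i\mathcal M_a-\frac12\int_a^t\nu)$ has modulus at most $1$. It\^o's formula for it
gives
\[
\Big|\bE\big[e^{i\mathcal M_t}\,\big|\,\cF^\eps_s\big]-e^{-\frac12\int_s^t\nu}\Big|
\le\frac12\bE\Big[\int_s^t\big|\eps^{-2}\Upsilon(\Phi(\phi_a))(u_{a/\eps^2})-\nu_a\big|\dd a
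\,\Big|\,\cF^\eps_s\Big].
\]
By \eqref{e:QV}, the right-hand side is $O(\eps^\alpha)$ in $L^2(\bP)$. Together with
\eqref{e:martapprox}, this proves (ii).

Now let $0\le t_1\le\dots\le t_k\le T$ and $\phi_1,\dots,\phi_k\in\sS$. Let $\eta^0$ be the
solution of \eqref{e:SHE} started from $0$. For solutions of \eqref{e:SHE}, the difference in (ii)
is exactly zero. So conditioning successively on
$\cF^\eps_{t_{k-1}},\dots,\cF^\eps_{t_1},\cF^\eps_0$ and applying (ii) each time yields
\[
\Big\|\bE\Big[e^{i\sum_l(\eta^\eps_{t_l}-P_{t_l}\eta^\eps_0)(\phi_l)}\,\Big|\,\cF^\eps_0\Big]
-\bE\Big[e^{i\sum_l\eta^0_{t_l}(\phi_l)}\Big]\Big\|_{L^2(\bP)}\lesssim\eps^\alpha .
\]
As $\eta^\eps_0$ is a white noise, the finite-dimensional distributions of $\eta^\eps$ converge to
those of the process in (i). With Proposition~\ref{p:tight}, this proves (i).

Finally, the difference inside the last norm is bounded by $2$. Multiply it by
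$q_\eps(\eta_0^\eps)$ and take expectations. The result tends to $0$ under either hypothesis of
Corollary~\ref{cor:nonstat}, which proves the corollary.
\end{proof}

\appendix

\section{Existence of stationary solutions}\label{a:exist}

The construction is the usual Galerkin argument, as in \cite{GJ}.

\begin{lemma}\label{l:exist}
For every $F\in L^2(\gamma;\R^d)$, equation \eqref{e:SBE} has a stationary solution on $\R^d$ and
on every torus of side larger than $4$.
\end{lemma}

\begin{proof}
First take a torus and $F\in C_c^\infty$, and replace $\rho$ by a symmetric partial sum $\rho_k$ of
its Fourier series. The equation splits into a Lipschitz SDE for finitely many modes and independent
Ornstein--Uhlenbeck processes for the others. Put $v=\rho_k*u$. The drift $\nabla\cdot\rho_k*F(v)$
is orthogonal to $u$, because $\int F(v)\cdot\nabla v=0$. It is divergence free in $u$, because
$\nabla(\rho_k*\rho_k)(0)=0$. So $\P$ is invariant, and time reversal changes the sign of this
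drift. Thus (a)--(c) of Definition~\ref{def:sol} hold for the approximation.

We now take three limits in turn: $k\to\infty$; an approximation of $F$ in $L^2(\gamma)$ by
functions in $C_c^\infty$; and, for $\R^d$, periodically extended solutions on tori of growing side.
In each case, for a fixed test function, the martingale is a Brownian motion of bounded variance.
The drift is bounded in $L^2$ uniformly in time, by \eqref{e:range} in the last two cases. Mitoma's
criterion gives tightness, and we pass to a subsequential limit, which satisfies (a).

For compactly supported $\phi$, the functionals $\int F(\rho*u)\cdot\nabla\rho*\phi$ of the
approximations converge in $L^2(\P)$ to the limiting one. The latter can be approximated in
$L^2(\P)$ by bounded continuous local cylinder functions. On the relevant bounded set, all one-time
marginals are white noise. So the error of this approximation is small uniformly along the sequence,
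and the time integrals of the drift converge jointly with the process. The martingales are Brownian,
so their squares are uniformly integrable. Hence (b) and (c) hold in the limit. They extend to all
$\phi\in\sS$ by continuity in $L^2$.
\end{proof}

\end{document}
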